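# Circle actions and codimension one attractors in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every non-elementary cubulated hyperbolic group has a finite index subgroup acting on the circle with an equivariant map onto its Gromov boundary, continuous apart from finitely many orbits of jumps. As an application, in every dimension at least four we construct a flow with a codimension one hyperbolic attractor that is not a suspension, and whose only other recurrence is a finite set of periodic orbits. We also obtain $C^{1+\alpha}$ actions on the circle, with only hyperbolic fixed points, of fundamental groups of closed hyperbolic manifolds of every dimension.

## 1. Introduction

Barthelmé, Fenley and Mann [BFM] rebuild a pseudo-Anosov flow from a group action on a bifoliated plane. Their model is Thurston's description of skew Anosov flows by actions on the line that commute with a translation [Thu].

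Fenley, Mann and Potrie [FMP] found that such actions also produce flows in higher dimensions. Suppose that the fundamental group of a closed hyperbolic $n$-manifold acts minimally on the circle, with a continuous equivariant map to the sphere at infinity. Then the associated flat circle bundle carries a codimension one topological Anosov flow. With $n=3$ they obtained smooth examples, disproving Verjovsky's conjecture that codimension one Anosov flows in dimension at least four are suspensions. They point out that all known actions of this kind have $n\le 3$.

In this work we build circle actions from cube complexes, with no restriction on dimension. Our boundary maps may be discontinuous, but only on finitely many orbits. Each of these orbits costs the resulting flow one isolated periodic orbit.

### Statement of results

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Actions on the circle preserve orientation.

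**Definition 1.1.** Let a hyperbolic group $\Gamma$ act minimally on $S^1$. A *Cannon–Thurston map with jumps* is a pair of equivariant maps $f_-,f_+\colon S^1\to\partial\Gamma$ such that, for every $t$,
$$\lim_{s\uparrow t}f_\pm(s)=f_-(t),\qquad \lim_{s\downarrow t}f_\pm(s)=f_+(t).$$
A *jump* is a point $t$ with $f_-(t)\ne f_+(t)$.

If there are no jumps, this is an ordinary Cannon–Thurston map, that is, a continuous equivariant map $S^1\to\partial\Gamma$.

**Theorem 1.2.** *Every non-elementary cubulated hyperbolic group has a torsion-free finite index subgroup $\Gamma$ with a faithful minimal action on $S^1$ that lifts to $\mathbb R$ and admits a Cannon–Thurston map with jumps. The images of $f_-$ and $f_+$ together cover $\partial\Gamma$. The jumps form finitely many orbits, and each jump has infinite cyclic stabilizer.*

Closed hyperbolic manifolds with cubulated fundamental group exist in every dimension: arithmetic manifolds of simplest type are examples [BHW]. The next result therefore applies for every $n\ge3$.

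**Theorem 1.3.** *Let $M_0$ be a closed hyperbolic $n$-manifold, $n\ge 3$, with cubulated fundamental group. There are a finite cover $M$ of $M_0$ and a nonsingular $C^\infty$ Axiom A flow on $M\times S^1$ such that:*

1. *the nonwandering set consists of one transitive hyperbolic attractor $\Lambda$ and finitely many repelling periodic orbits;*
2. *the weak unstable manifolds of $\Lambda$ have codimension one;*
3. *the flow on $\Lambda$ is not orbit equivalent to a suspension.*

*Either the flow is Anosov, or $\Lambda$ is locally the product of $\mathbb R^n$ and a Cantor set.*

Codimension one expanding attractors of diffeomorphisms in dimension at least three are, up to finite covers, derived from toral automorphisms [Ply]. To our knowledge, the only previous examples for flows in dimension at least five were their suspensions. Theorem 1.3 shows that the analogue of Verjovsky's conjecture for attractors fails in every dimension at least four.

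**Remark 1.4 (What is not proved).** We do not know how to remove the jumps. Thus we fall short of constructing exotic *Anosov* flows in dimension at least five. When $n$ is even, jumps are unavoidable for actions that lift to $\mathbb R$; see Remark 5.3.

### A condition for boundary maps

We obtain the actions from orders with a convergence property. Let $z$ generate the second factor of $\Gamma\times\mathbb Z$, and let $\lambda\colon\Gamma\times\mathbb Z\to\Gamma$ be the projection.

**Definition 1.5.** A *regulated order* for a hyperbolic group $\Gamma$ is a left-invariant linear order on $\Gamma\times\mathbb Z$ such that:

1. $z$ is positive, and its powers are unbounded above and below;
2. for every bounded, strictly monotone sequence $x_i$, the sequence $\lambda(x_i)$ converges to a point of $\partial\Gamma$.

**Theorem 1.6.** *Every cubulated hyperbolic group has a finite index subgroup with a regulated order.*

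The proof has two steps. The first amalgamates regulated orders along a tree, provided that they agree on the edge groups. The second arranges this agreement, by folding all the vertex groups into one hyperbolic group with a simpler cubulation.

### Earlier constructions

Invariant sphere-filling curves originate with Cannon and Thurston [CT]. See [FMP] for those coming from pseudo-Anosov flows, and [CL] for a general theory in the 2-sphere.

Cubulated hyperbolic groups virtually embed in right-angled Artin groups [Ago, HW]. Hence they are virtually orderable [DK] and virtually act on the circle by $C^1$ diffeomorphisms [FF]. Those constructions give no control relative to the Gromov boundary.

Amalgams of orders and of circle actions are studied in [BG, BS, Kov]. Section 3 is in that tradition; what it adds is that the convergence property survives. Section 4 rests on the Dehn filling theorems of Groves and Manning [GM] and Wise [Wis]. Section 5 adapts the leafwise flow of [FMP] and their choice of smooth structure, which they credit to Tholozan.

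### Applications

**Theorem 1.7.** *Let $M$ be as in Theorem 1.3. For every $\alpha<1/(n-1)$, the group $\pi_1(M)$ acts faithfully on the circle by $C^{1+\alpha}$ diffeomorphisms. All fixed points of nontrivial elements are hyperbolic, and their number is uniformly bounded.*

The jumps can be filled at the price of enlarging the group.

**Corollary 1.8.** *The group $\Gamma$ of Theorem 1.2 is a quasiconvex subgroup of a hyperbolic group $\widehat\Gamma$ that acts on $S^1$ with a continuous equivariant surjection $S^1\to\partial\widehat\Gamma$. In particular, there are Cannon–Thurston maps from the circle onto boundaries containing spheres of any prescribed dimension.*

### Outline

Section 2 deduces Theorem 1.2 from Theorem 1.6. Section 3 treats amalgams, and Section 4 completes the proof of Theorem 1.6. Section 5 proves Theorems 1.3 and 1.7, and Section 6 proves Corollary 1.8.

## 2. Motivation: from an order to a boundary map

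The example to keep in mind is the fundamental group of a compact hyperbolic surface with boundary. Its limit set is a Cantor set in the circle. Collapsing the complementary intervals gives a minimal action, with one jump for each lift of a boundary geodesic. A regulated order always produces a similar picture.

**Proposition 2.1.** *If a non-elementary hyperbolic group $\Gamma$ has a regulated order, then it has an action with all the properties listed in Theorem 1.2.*

*Proof.* Being orderable, $\Gamma$ is torsion-free. Take the dynamical realization of the order. This is an action of $\Gamma\times\mathbb Z$ on $\mathbb R$ for which $x\mapsto x(0)$ is strictly increasing and unbounded in both directions. The element $z$ has no fixed point, so $\Gamma$ acts on the circle $\mathbb R/\langle z\rangle$.

We use the following fact repeatedly. Two strictly increasing sequences, each cofinal in the other, have subsequences that interleave. If they are bounded, their images under $\lambda$ therefore have the same limit.

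*There is no finite orbit on the circle.* Otherwise the elements of a finite index subgroup have lifts fixing some $t\in\mathbb R$. These lifts preserve the set $\{x:x(0)<t\}$. It has no maximum, because left multiplication is free. Its cofinal increasing sequences then determine a point of $\partial\Gamma$ fixed by a finite index subgroup, which is impossible.

So the action on the circle is minimal or has an exceptional minimal set. Collapse the complementary intervals, if any. We obtain a minimal action, lifting to $\mathbb R$, and a weakly increasing equivariant map $\pi\colon\Gamma\times\mathbb Z\to\mathbb R$ with dense image.

*The boundary map.* Let $f_-(t)$ be the limit of $\lambda(x)$ as $\pi(x)$ tends to $t$ strictly from below, and define $f_+(t)$ from above. The limits exist by interleaving. The maps $f_\pm$ are equivariant and descend to the circle.

If $U$ is a closed neighborhood of $f_-(t)$ in $\Gamma\cup\partial\Gamma$, then $\lambda(x)\in U$ whenever $\pi(x)$ lies in some interval $(t-\varepsilon,t)$. Hence $f_\pm(s)\in U$ for $s$ in that interval. The same holds on the right, which verifies Definition 1.1.

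The union of the images of $f_\pm$ is closed and invariant, so it is $\partial\Gamma$. An element acting trivially on the circle thus acts trivially on $\partial\Gamma$, and is trivial.

*The jumps.* Because one-sided limits exist and the circle is compact, for each $\varepsilon>0$ only finitely many $t$ satisfy $d(f_-(t),f_+(t))\ge\varepsilon$.

There is $\varepsilon_0>0$ such that any two distinct boundary points are moved $\varepsilon_0$ apart by infinitely many elements of $\Gamma$: move points of a geodesic joining them to the identity. It follows that the jumps form finitely many orbits and have infinite stabilizers. Such a stabilizer fixes two boundary points, so it is infinite cyclic. ∎

It is convenient to order other sets than $\Gamma\times\mathbb Z$. Suppose that $\Gamma$ acts freely and cocompactly on a hyperbolic cube complex $X$. Let $\Omega$ be a set with an action of $\langle z\rangle$ and a $z$-invariant map $\lambda\colon\Omega\to X^0$. Call a $z$-invariant linear order on $\Omega$ *regulated* if:

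* $x<zx$ for all $x$, and every $z$-orbit is unbounded in both directions;
* $\lambda$ sends bounded, strictly monotone sequences to sequences converging to points of $\partial X$.

**Observation 2.2.** *Let $E$ be a nonempty $\Gamma$-set with a finite-to-one equivariant map to $X^0$. Then $E\times\mathbb Z$ has a $\Gamma$-invariant regulated order if and only if $\Gamma$ has a regulated order.*

*Proof.* In one direction, restrict to an orbit. In the other, choose orbit representatives $a_1,\dots,a_r$, and compare points $(\gamma a_i,k)$ first by $(\gamma,k)$ and then by $i$. ∎

## 3. The case of a tree: amalgamating regulated orders

Let $\Gamma$ act freely and cocompactly on a hyperbolic CAT(0) cube complex $X$. Let $\mathcal H$ be a nonempty invariant family of pairwise disjoint hyperplanes, none of which has its sides exchanged by an element of $\Gamma$.

Let $T$ be the dual tree, whose edges we identify with the members of $\mathcal H$. Orient them invariantly. A vertex $v$ of $T$ corresponds to a convex subcomplex $X_v$, called a *piece*, which is a component of the complement of the open carriers.

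Let $E$ be the set of oriented edges of $X$ dual to members of $\mathcal H$. Put $\Omega=E\times\mathbb Z$, let $\lambda(a,k)$ be the initial vertex of $a$, and put $\Omega_v=\lambda^{-1}(X_v)$.

For an edge $e$ of $T$ at $v$, the *face* $F_{e,v}\subset\Omega_v$ consists of the points $(a,k)$ with $a$ dual to $e$. Distinct faces are disjoint. If $w$ is the other endpoint of $e$, reversing $a$ gives a bijection $F_{e,v}\to F_{e,w}$. We call corresponding points *twins*.

**Proposition 3.1.** *Assume that:*

1. *distinct members of $\mathcal H$ in the same $\Gamma$-orbit have disjoint limit sets;*
2. *the sets $\Omega_v$ carry regulated orders, forming a $\Gamma$-invariant family;*
3. *the twin bijections preserve order.*

*Then these orders extend to a $\Gamma$-invariant regulated order on $\Omega$.*

We add the orbits of edges one at a time. Let $T_k$ be the forest consisting of all vertices and the first $k$ orbits of edges. Suppose that, for every component of $T_{k-1}$, the union of its sets $\Omega_v$ has been given a regulated order, invariantly and extending the original orders.

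Take a component of $T_k$, and contract the components of $T_{k-1}$ inside it. The result is a tree with a regulated ordered set at each vertex and an order-preserving bijection of faces at each edge. Rename this tree $T$, and these sets $\Omega_v$. All its edges now lie in one $\Gamma$-orbit, so hypothesis (1) gives:

$(*)$ *No bounded, strictly monotone sequence in $\Omega_v$ alternates between two different faces belonging to edges of $T$.*

Indeed, its limit would lie in the limit sets of both hyperplanes.

It suffices to construct a regulated order on $\bigsqcup_v\Omega_v$ that extends the given ones and involves no choices. Invariance is then automatic.

### 3.1. The order

A *cut* of an ordered set is a partition into nonempty subsets $L<R$. Let $\widehat\Omega_v$ be obtained from $\Omega_v$ by inserting one new point in every cut.

For an edge $e$ at $v$, partition $\widehat\Omega_v$ into *$e$-slots*. These are the singletons in $F_{e,v}$ and the maximal convex subsets of its complement. Faces are unbounded, and every cut of a face contains an inserted point. So slots of the second kind correspond bijectively to cuts of $F_{e,v}$.

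The twin bijection therefore matches the $e$-slots at the two endpoints of $e$, preserving their order. If $e$ is oriented from $v$ to $w$, order $\widehat\Omega_v\sqcup\widehat\Omega_w$ by slot, placing each slot of $v$ immediately before its matching slot of $w$. Let $<$ be the transitive closure of all these orders.

Call a cut of $\widehat\Omega_v$ an *$e$-cut* if it splits no $e$-slot. Any interval with endpoints on opposite sides of an $e$-cut meets $F_{e,v}$.

**Lemma 3.2.** *If $e\ne e'$ are edges at $v$, then no cut is both an $e$-cut and an $e'$-cut.*

*Proof.* A cut $(L,R)$ of $\widehat\Omega_v$ induces a cut of $\Omega_v$. The point inserted there is either $\max L$ or $\min R$. By symmetry, suppose that it is $\max L$.

This point belongs to no face. If $(L,R)$ is an $e$-cut, it follows that every nonempty initial segment of $R$ meets $F_{e,v}$. Suppose that the same holds for $e'$. If $R$ has a minimum, that point lies in both faces. Otherwise there is a bounded decreasing sequence alternating between the faces, contrary to $(*)$. ∎

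We say that a point lies *beyond $e$ from $v$* if its vertex is separated from $v$ by $e$.

**Lemma 3.3.** *The relation $<$ is a linear order on $\bigsqcup_v\widehat\Omega_v$. Suppose that $e$ joins $v$ to $w$ and that $x$ lies beyond $e$ from $v$. Then $a\le x\le b$ for two points $a,b$ of one $e$-slot of $\widehat\Omega_w$, and $x$ determines an $e$-cut of $\widehat\Omega_v$, which depends only on that slot.*

*Proof.* Suppose that the defining inequalities contain a cycle, and choose a shortest one. It is not contained in a single $\widehat\Omega_v$. Choose a leaf $w$ of the finite subtree it visits, with neighbor $v$.

A maximal run of terms in $\widehat\Omega_w$ is preceded and followed by terms in $\widehat\Omega_v$. Since $\widehat\Omega_v\sqcup\widehat\Omega_w$ is linearly ordered, the run can be deleted. This gives a shorter cycle, a contradiction. So $<$ is a partial order.

We prove the second assertion by induction on the distance from $v$ to the vertex of $x$. If $x\in\widehat\Omega_w$, take $a=b=x$. Otherwise $x$ determines an $e'$-cut of $\widehat\Omega_w$ for some $e'\ne e$. By Lemma 3.2, this cut splits an $e$-slot, which gives $a$ and $b$.

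Every point of $\widehat\Omega_v$ lies below or above that entire slot, according to its own slot. Thus $x$ is comparable with all of $\widehat\Omega_v$ and determines an $e$-cut. In particular, the order is linear. ∎

The order is $z$-invariant. Every point lies between two points of any given $\Omega_v$, so $z$-orbits are unbounded.

### 3.2. Convergence

Fix a metric on $X\cup\partial X$ inducing its topology, and a base vertex $o$ of $X$. For a hyperplane $e$, let $B_e$ be the union of its carrier and the halfspace not containing $o$. This set is convex. Since $X$ is hyperbolic and locally finite,

$(**)$ *for each $\varepsilon>0$, only finitely many of the sets $B_e$ have diameter greater than $\varepsilon$.*

**Lemma 3.4.** *The restriction of $<$ to $\bigsqcup_v\Omega_v$ is regulated.*

*Proof.* Let $x_i$ be bounded and strictly increasing; the decreasing case is symmetric. The *position* of $x_i$ at $v$ is $x_i$ itself if $x_i\in\Omega_v$, and otherwise the cut of $\widehat\Omega_v$ that it determines. Positions are weakly increasing in $i$. Call $v$ *active* if they are not eventually constant.

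*Case 1: no vertex is active.* At each vertex, the eventual position is a cut. By Lemmas 3.2 and 3.3, there is a unique edge at that vertex beyond which the sequence eventually lies.

Following these edges gives a ray in $T$ without backtracking. Choose $o$ in a piece belonging to its first vertex. For each edge $e$ of the ray, $\lambda(x_i)$ eventually lies in $B_e$. By $(**)$, it converges to a point of $\partial X$.

*Case 2: some vertex is active.* For an active vertex $v$, put
$$I_v(i)=\{y\in\widehat\Omega_v: x_i<y<x_j\text{ for some }j\}.$$
These sets are convex, bounded and nested, with empty intersection. Each contains infinitely many points of $\widehat\Omega_v$. Between two inserted points there is a point of $\Omega_v$, so each meets $\Omega_v$.

Since $\Omega_v$ is regulated, interleaving sequences gives a point $\xi_v\in\partial X$ such that
$$\lambda\bigl(I_v(i)\cap\Omega_v\bigr)\longrightarrow\xi_v\quad\text{uniformly as }i\to\infty. \tag{3.1}$$

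For all $j$ sufficiently large in terms of $v$ and $i$, the set $I_v(i)$ has points on both sides of $x_j$. For these $j$,
$$x_j\text{ lies beyond }e\text{ from }v\quad\Longrightarrow\quad F_{e,v}\cap I_v(i)\ne\emptyset. \tag{3.2}$$

*Claim. Suppose that $v$ is active, $e$ joins $v$ to $w$, and infinitely many terms lie beyond $e$ from $v$. Then $w$ is active and $\xi_w=\xi_v$.*

Each position at $v$ is taken only finitely often. By Lemma 3.3, these terms therefore fall in infinitely many $e$-slots of $w$. So $w$ is active.

By (3.2), every $I_v(i)$ meets $F_{e,v}$, and hence contains infinitely many of its points. Choose three of them. The twin of the middle one lies between the outer two, so it belongs to $I_w(i)$. Twins have adjacent images under $\lambda$. Now (3.1) proves the claim.

Fix an active vertex $v$, and choose $o$ in a piece belonging to it. Given $\varepsilon>0$, let $U$ be a finite subtree containing $v$ and every edge $e$ of $T$ with $\operatorname{diam}B_e>\varepsilon$. Let $w_j$ be the vertex of $U$ closest to the vertex of $x_j$.

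For large $j$, the vertex $w_j$ is one that occurs infinitely often. Applying the claim along the path from $v$ shows that $w_j$ is active and $\xi_{w_j}=\xi_v$.

Fix $i$ and let $j$ be large. If $x_j\in\Omega_{w_j}$, then $x_j\in I_{w_j}(i)$. Otherwise $x_j$ lies beyond an edge $e$ leaving $U$ at $w_j$. By (3.2), some point of $F_{e,w_j}$ belongs to $I_{w_j}(i)$. Its image and $\lambda(x_j)$ both lie in $B_e$, so they are at most $\varepsilon$ apart.

There are finitely many possible $w_j$, so (3.1) gives $\limsup_j d(\lambda(x_j),\xi_v)\le\varepsilon$. As $\varepsilon$ is arbitrary, $\lambda(x_j)\to\xi_v$. ∎

This proves Proposition 3.1.

## 4. General case: folding the pieces

We use the following known facts about a cubulated hyperbolic group $G$.

* It is virtually special [Ago]. In particular, a torsion-free finite index subgroup acts on the given cube complex without exchanging the sides of any hyperplane, and without moving any hyperplane to one that crosses it.
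* Double cosets of quasiconvex subgroups are closed in the profinite topology [HW, Min].
* If $C$ is quasiconvex, the elements $g$ with $C\cap gCg^{-1}$ infinite form finitely many double cosets of $C$ [GMRS]. Two quasiconvex subgroups with finite intersection have disjoint limit sets.

We also need a consequence of the work of Groves and Manning.

**Theorem 4.1** ([GM]). *Let a cubulated hyperbolic group $G$ act cocompactly, but not necessarily properly, on a CAT(0) cube complex $Z$. Assume that the cell stabilizers are quasiconvex. Then there is a normal subgroup $K$ such that $G/K$ is hyperbolic, $Z/K$ is a CAT(0) cube complex, and $G/K$ acts properly on $Z/K$.*

This statement is obtained by repeating the inductive step in the proof of [GM, Theorem D], which we recall.

If some cell stabilizer is infinite, the cell stabilizers induce a peripheral structure on $G$. One performs a sufficiently long Dehn filling, compatible with the cell stabilizers, along finite index subgroups of the peripheral groups. By Wise's Malnormal Special Quotient Theorem [Wis], the filling can be chosen with hyperbolic, virtually special quotient. The quotient complex is CAT(0) by [GM, Theorem F]. Its cell stabilizers are quasiconvex, and their height has decreased; see [GM] and the appendix to [Ago]. After finitely many steps the height is zero, which means that the cell stabilizers are finite.

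An *$m$-coloring* of a cube complex assigns one of the colors $1,\dots,m$ to each hyperplane, so that crossing hyperplanes have different colors. Edges inherit the colors of their dual hyperplanes. In this section, pieces are taken with respect to the family $\mathcal H$ of hyperplanes of color $m$.

**Lemma 4.2 (Folding).** *Let a hyperbolic group $G$ act properly and cocompactly on a CAT(0) cube complex $X$, preserving an $m$-coloring, where $m\ge1$. Then there are:*

* *a finite index subgroup $G_1$, acting freely and without exchanging sides of hyperplanes;*
* *a hyperbolic quotient $\overline G$ of $G_1$, acting properly and cocompactly on a CAT(0) cube complex $\overline X$ and preserving an $(m-1)$-coloring;*
* *an equivariant map $q\colon X\to\overline X$ that collapses every edge of color $m$ and embeds every piece isometrically.*

*Proof.* We may assume that $G$ is torsion-free and exchanges the sides of no hyperplane. Let $Z$ be obtained from $X$ by collapsing the edges of color $m$. This is the CAT(0) cube complex dual to the remaining hyperplanes [CS]. Each piece $X_v$ maps isomorphically onto a convex subcomplex $Z_v$.

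The action on $Z$ is cocompact. The stabilizer of a cell acts cocompactly on the convex subcomplex of $X$ formed by the cubes mapping onto that cell. Thus cell stabilizers are quasiconvex.

We first protect the pieces from identifications. Let $a\ne b$ be edges of some $Z_v$ at a vertex $p$, and consider
$$D_{a,b}=\{g\in\operatorname{Stab}(p):gb=a\}.$$
This set is empty or a coset of $\operatorname{Stab}(b)$, and does not contain $1$.

If $a$ and $b$ do not span a square in $Z_v$, consider also
$$D'_{a,b}=\{g\in\operatorname{Stab}(p):a\text{ and }gb\text{ span a square in }Z\}.$$
By cocompactness, $\operatorname{Stab}(a)$ has finitely many orbits of squares containing $a$. Hence $D'_{a,b}$ is a finite union of double cosets $\operatorname{Stab}(a)\,g\operatorname{Stab}(b)$. It does not contain $1$, because $Z_v$ is convex.

Up to the action of $G$, there are finitely many tuples $(v,p,a,b)$, since each comes from two edges at a vertex of $X$. By separability of double cosets, some finite index normal subgroup $G_1$ misses all the sets $D_{a,b}$ and $D'_{a,b}$.

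Apply Theorem 4.1 to the action of $G_1$ on $Z$. Put $\overline G=G_1/K$ and $\overline X=Z/K$, and let $q$ be the composite $X\to Z\to\overline X$. The coloring descends, since $K$ preserves colors and every square has two different colors.

As $K\subset G_1$, the map $Z_v\to\overline X$ is injective on the vertices of each link, and sends nonadjacent vertices to nonadjacent vertices. It is therefore a local isometry. A local isometry between CAT(0) cube complexes is an isometric embedding. ∎

*Proof of Theorem 1.6.* After passing to a finite index subgroup, coloring hyperplanes by their orbits gives an invariant $m$-coloring for some $m$. We induct on $m$.

If $m=0$, the complex is a point and the group is finite. The trivial subgroup has a regulated order.

Let $m\ge1$. We may assume that the color $m$ occurs. Apply Lemma 4.2. By induction and Observation 2.2, some torsion-free finite index subgroup of $\overline G$ preserves a regulated order on $\overline X^0\times\mathbb Z$. Let $G_2$ be its preimage in $G_1$.

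Let $C$ be the stabilizer in $G_2$ of a hyperplane of color $m$. Apart from $C$ itself, only finitely many double cosets $CgC$ have $C\cap gCg^{-1}$ infinite. Choose a finite index normal subgroup $\Gamma$ of $G_2$ missing all these double cosets, for each orbit of such hyperplanes. Then $\Gamma$ satisfies hypothesis (1) of Proposition 3.1.

Number the finitely many $\Gamma$-orbits of $E$. Order each $\Omega_v$ by comparing points $(a,k)$ first through
$$\bigl(q(\lambda(a,k)),\,k\bigr)\in\overline X^0\times\mathbb Z,$$
and then through the number of the orbit of $a$. This is a linear order. Indeed, $q$ is injective on $X_v$, and two edges in the same orbit with the same initial vertex are equal. The resulting family of orders is $\Gamma$-invariant.

A bounded, strictly monotone sequence in $\Omega_v$ gives a bounded monotone sequence in $\overline X^0\times\mathbb Z$ in which each value occurs finitely often. Its image in $\overline X$ converges to a boundary point. Since $q$ embeds $X_v$ isometrically, its image in $X_v$ also converges to a boundary point. This gives hypothesis (2).

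Distinct edges in a face have distinct initial vertices, so the second comparison is never needed within a face. Twins have the same image in $\overline X^0\times\mathbb Z$, because $q$ collapses edges of color $m$. This gives hypothesis (3).

Proposition 3.1 and Observation 2.2 now give a regulated order for $\Gamma$. ∎

Together with Proposition 2.1, this proves Theorem 1.2.

## 5. Application to flows

Let $M=\mathbb H^n/\Gamma$ be a closed hyperbolic manifold, $n\ge3$, with an action as in Theorem 1.2.

Replace each jump $t$ by a copy of the compactified geodesic from $f_-(t)$ to $f_+(t)$. We obtain a new circle with a $\Gamma$-action, still lifting to $\mathbb R$, and an equivariant map
$$F\colon S^1\longrightarrow\mathbb H^n\cup\partial\mathbb H^n.$$
It is continuous, because only finitely many of the inserted geodesics have diameter above any given bound in the closed ball.

Call the inserted open intervals *gaps*, and let $\mathcal K=F^{-1}(\partial\mathbb H^n)$ be their complement. The action on $\mathcal K$ is minimal. If there is a jump, the gaps are dense and $\mathcal K$ is a Cantor set. Otherwise $\mathcal K=S^1$.

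### 5.1. A smooth structure on the circle

For $p\in\mathbb H^n$, put $h_p(x)=\log\cosh d(x,p)$. For $p\in\partial\mathbb H^n$, let $h_p$ be a Busemann function, decreasing toward $p$.

In the hyperboloid model, both functions are $\log|\langle x,p\rangle|$ up to a constant. Thus their differences and derivatives depend smoothly on $p$ in the closed ball. Moreover,
$$\operatorname{Hess}h_p=g-dh_p\otimes dh_p,\qquad
|\nabla h_p|=\begin{cases}\tanh d(x,p),&p\in\mathbb H^n,\\ 1,&p\in\partial\mathbb H^n.\end{cases} \tag{5.1}$$

**Lemma 5.1.** *Given $\alpha<1/(n-1)$, there are $\delta\ge n-1$ with $\alpha\delta\le1$, and finite nonatomic measures $\nu_x$ of full support on $S^1$, such that $\gamma_*\nu_x=\nu_{\gamma x}$ and*
$$\frac{d\nu_x}{d\nu_y}(t)=\exp\bigl(\delta(h_{F(t)}(y)-h_{F(t)}(x))\bigr). \tag{5.2}$$

*Proof.* Suppose first that there are jumps, and choose $\delta>n-1$ with $\alpha\delta\le1$. On each gap, let $\nu_x$ be arclength along its geodesic, weighted by $\cosh(d(x,\cdot))^{-\delta}$. Give $\mathcal K$ measure zero.

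There are finitely many orbits of gaps, each with cocompact stabilizer. So the total mass is at most a constant times $\sum_\gamma e^{-\delta d(x,\gamma x)}$, which is finite. The other properties are immediate.

If there are no jumps, then $F$ is uniformly finite-to-one by [FMP, Corollary 1.5]. Take $\delta=n-1$ and
$$\nu_x(A)=\int\#\bigl(A\cap F^{-1}(\xi)\bigr)\,d\mu_x(\xi),$$
where $\mu_x$ is visual measure. This is a finite nonatomic measure satisfying (5.2). Its support is nonempty and invariant, hence is the whole circle. ∎

Use the Poincaré ball with center $o$, and parametrize the circle by $\nu_o$. By (5.2), every $\gamma\in\Gamma$ acts as a $C^1$ diffeomorphism, with
$$\gamma'(t)=\exp\bigl(\delta(h_{F(t)}(o)-h_{F(t)}(\gamma^{-1}o))\bigr). \tag{5.3}$$
The action is $C^\infty$ on the union of the gaps.

**Lemma 5.2.** *The map $F$ is Hölder continuous with exponent $1/\delta$.*

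*Proof.* Let $p=F(s)$ and $r=|F(s)-F(t)|>0$, using Euclidean distance. We show that $\nu_o([s,t])\ge cr^\delta$. Here and below, $c$ denotes a positive constant independent of $s,t$.

Suppose that $1-|p|\ge r$. Until it leaves the Euclidean ball of radius $r/2$ about $p$, the curve runs along the geodesic of a gap. At a point $p'$ of this arc, the density of $\nu_o$ with respect to Euclidean length is comparable to $(1-|p'|)^{\delta-1}\ge cr^{\delta-1}$. The estimate follows.

Now suppose that $1-|p|<r$. Choose $x$ on a radius through $p$ with $1-|x|=r/2$. An isometry taking $x$ to $o$ moves $F(s)$ and $F(t)$ at least $c$ apart. By cocompactness of $\Gamma$ and uniform continuity of $F$, we get $\nu_x([s,t])\ge c$.

Since $d(o,x)\le\log(4/r)$, equation (5.2) gives $\nu_o\ge cr^\delta\nu_x$. This proves the estimate. ∎

*Proof of Theorem 1.7.* By (5.3) and Lemma 5.2, the action is $C^{1+\alpha}$. It is faithful because it is faithful on $\partial\mathbb H^n$.

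Suppose that $\gamma\ne1$ fixes $t$. Then $F(t)$ is an endpoint of the axis of $\gamma$. By (5.3), the derivative at $t$ is $e^{-\delta\ell}$ or $e^{\delta\ell}$, according as that endpoint is attracting or repelling. Here $\ell>0$ is the translation length.

So fixed points are hyperbolic and finite in number, and consecutive ones map to opposite ends of the axis. Conjugate $\gamma$ so that its axis meets a fixed compact set. The two ends are then a definite distance apart, and uniform continuity of $F$ bounds the number of fixed points. ∎

### 5.2. Proof of Theorem 1.3

We construct a repeller, and reverse time at the end.

Let $N=(\mathbb H^n\times S^1)/\Gamma$, with its horizontal $C^1$ foliation $\mathcal F$. To see that the bundle is trivial, lift the action to $\mathbb R$ and normalize $z$ to be translation by $1$. Choose a smooth compactly supported $\psi\ge0$ with $\sum_\gamma\psi(\gamma^{-1}x)=1$, and put
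$$u(x,t)=\sum_\gamma\psi(\gamma^{-1}x)\,\gamma^{-1}(t).$$
This function is $\Gamma$-invariant, with $\partial_tu>0$ and $u(x,t+1)=u(x,t)+1$. It gives a $C^1$ diffeomorphism $N\to M\times S^1$.

**The vector field.** Define a field tangent to $\mathcal F$ by
$$Y_0(x,t)=-\nabla h_{F(t)}(x).$$
It and its leafwise derivatives are continuous on $N$, and it is smooth over the gaps.

For $t$ in a gap, put $r(x,t)=d(x,F(t))$. The set $V=\{r<1\}\subset N$ is a finite union of disc bundles over circles, one for each orbit of gaps. The field $Y_0$ vanishes exactly on their cores.

Using convolution in $t$ and a partition of unity, choose a field $Y_1$ tangent to $\mathcal F$ that is $C^1$ in the product charts, equals $Y_0$ near $\overline V$, and is close to $Y_0$ in the leafwise $C^1$ topology.

On each component of $V$, simultaneous translation of $x$ and $F(t)$ along the geodesic of the gap generates a smooth field $W$ preserving $r$. Set
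$$Y=Y_1+\chi(r)W,$$
where $\chi$ equals $1$ near $0$ and vanishes for $r\ge1/2$. This field is nonsingular and $C^1$ in the product charts, so it generates a $C^1$ flow $\varphi$.

**The complement of the repeller.** In $V$ we have $\dot r=-\tanh r$. Each core is therefore a hyperbolic attracting periodic orbit, attracting its whole component of $V$.

Outside $V$, the flow preserves $t$, and (5.1) shows that $h_{F(t)}$ decreases at a definite rate. For $t$ in a gap this function is bounded below, so the orbit enters $V$. For $t\in\mathcal K$, the horizontal leaf is invariant and misses $\overline V$. Consequently
$$\Lambda=(\mathbb H^n\times\mathcal K)/\Gamma=\bigcap_{\tau\ge0}\varphi^{-\tau}(N\smallsetminus V) \tag{5.4}$$
is a repeller, and its complement is the union of the basins of the cores.

**Hyperbolicity.** On $\Lambda$, equation (5.1) says that $|Y_0|=1$ and that the leafwise covariant derivative of $Y_0$ is $-\mathrm{id}$ on $Y_0^\perp$. For $Y_1$ close enough to $Y_0$, the flow therefore contracts $T\mathcal F/\mathbb RY$ uniformly.

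The measures $\nu_x$ define a continuous norm on $TN/T\mathcal F$. By (5.2), its logarithm grows along the flow at rate $-\delta\,dh_{F(t)}(Y)$, which is close to $\delta$.

Thus the linear flow on $TN/\mathbb RY$ over $\Lambda$ has a uniformly contracted invariant subbundle with uniformly expanded quotient. It follows that $\Lambda$ is hyperbolic, with one-dimensional strong unstable bundle. Local weak stable manifolds are open in the horizontal leaves. Since the leaves are connected, they are exactly the weak stable manifolds of $\Lambda$.

The chain recurrent set is hyperbolic, so the flow satisfies Axiom A and has no cycles [FH]. Some basic set in $\Lambda$ is a repeller, and hence contains an entire weak stable leaf. Every such leaf is dense in $\Lambda$, by minimality on $\mathcal K$. Thus $\Lambda$ is a single transitive basic set.

**It is not a suspension.** A periodic orbit in $\Lambda$ gives a nontrivial element $g\in\pi_1(N)=\Gamma\times\mathbb Z$ with a fixed point on the line. All fixed points of $g$ are hyperbolic and lie over $\mathcal K$. Since $g$ commutes with $z$, it has both attracting and repelling ones.

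Each fixed point gives a weak stable leaf that is not simply connected, and hence contains a closed orbit generating its fundamental group. Holonomy along closed orbits is expanding in forward time. An attracting and a repelling fixed point therefore give closed orbits $\beta,\beta'\subset\Lambda$ for which a positive power of $\beta$ is freely homotopic in $N$ to a negative power of $\beta'$.

Suppose that the flow on $\Lambda$ were orbit equivalent to a suspension. There would be a continuous map $\Lambda\to S^1$ of positive degree on every periodic orbit. It extends to a neighborhood of $\Lambda$, and so, by (5.4), to $\varphi^{-\tau}(N\smallsetminus V)$ for large $\tau$.

This set has the same fundamental group as $N$, because $V$ is a tubular neighborhood of finitely many circles and $\dim N\ge4$. The free homotopy above contradicts positivity of the two degrees.

**Smoothing.** By Hart's theorem [Har], a $C^1$ flow on a closed smooth manifold is $C^1$ conjugate to the flow of a $C^1$ vector field. Approximate that field in the $C^1$ topology by a $C^\infty$ field on $M\times S^1$.

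Axiom A flows without cycles are $\Omega$-stable [FH]. The approximation therefore has the same basic sets up to orbit equivalence, with the same stable and unstable dimensions. Reversing time proves (1)–(3). If there are no jumps then $\Lambda=N$ and the flow is Anosov. Otherwise the local description of $\Lambda$ follows from (5.4). ∎

**Remark 5.3.** If there are no jumps, $Y_0$ is a nowhere vanishing horizontal field on a trivial circle bundle. Restricting it to a section gives a nowhere vanishing vector field on $M$. For even $n$ this contradicts $\chi(M)\ne0$. So in even dimensions a genuine Cannon–Thurston map would require an action with nonzero Euler class.

## 6. Application to Cannon–Thurston maps

*Proof of Corollary 1.8.* If there are no jumps, take $\widehat\Gamma=\Gamma$. Otherwise let $t_1,\dots,t_r$ represent the orbits of jumps. Choose a generator $c_j$ of the stabilizer of $t_j$ with repelling point $f_-(t_j)$ and attracting point $f_+(t_j)$.

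Let $K_\Gamma$ be the cyclically ordered Cantor set obtained by splitting every jump into two points. The maps $f_\pm$ define a continuous equivariant map $K_\Gamma\to\partial\Gamma$.

For each $j$, let $\Sigma_j$ be the fundamental group of a hyperbolic one-holed torus. Its limit set $K_j$ is a cyclically ordered Cantor set with one orbit of gaps. Choose a generator $b_j$ of the stabilizer of one gap so that this gap runs from the attracting point of $b_j$ to its repelling point.

Form $\widehat\Gamma$ from $\Gamma$ and the groups $\Sigma_j$ by identifying $c_j$ with $b_j$. The subgroup $\langle b_j\rangle$ is malnormal in $\Sigma_j$, so $\widehat\Gamma$ is hyperbolic by the combination theorem [BF]. Its edge groups are cyclic, hence quasiconvex, and therefore so are its vertex groups.

Each vertex $v$ of the Bass–Serre tree carries a copy $K_v$ of $K_\Gamma$ or of some $K_j$, with a continuous map $f_v\colon K_v\to\partial\widehat\Gamma$. The edges at $v$ correspond to the gaps of $K_v$. For an edge $vw$, the endpoints of the two corresponding gaps have the same images, in opposite order.

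Cut $K_w$ open at its gap and insert it into the gap of $K_v$, identifying endpoints. Doing this at every edge gives a $\widehat\Gamma$-invariant cyclic order on the union of the sets $K_v$, on which the maps $f_v$ agree. The order is separable, and it is dense because every gap has been filled. Its completion is a circle. The added points are nested sequences of gaps, that is, ends of the tree.

Fix a base vertex. As in $(**)$, quasiconvexity of the edge groups implies that only finitely many branches of the tree have limit sets of diameter greater than a given $\varepsilon$. Send each added point to the single point common to the limit sets of its nested branches.

This defines an equivariant map $f\colon S^1\to\partial\widehat\Gamma$. Given $\varepsilon$, take a finite subtree containing all edges whose branches are larger than $\varepsilon$. The map $f$ is continuous on the union of the sets $K_v$ of this subtree. Its oscillation on the closure of each complementary interval is at most $\varepsilon$. Hence $f$ is continuous.

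Its image is closed and invariant, so $f$ is onto. The last assertion follows by starting with a cubulated closed hyperbolic manifold group. ∎
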